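# Polynomial-Level Integrality Gaps for Small-Set Expansion and Biased CSPs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The tight inapproximability bounds of Ghoshal and Lee for biased CSPs rest on the Small Set Expansion Hypothesis (SSEH). Together with the Exponential Time Hypothesis, SSEH predicts that convex hierarchies need $N^{\Omega(1)}$ levels to solve Small-Set Expansion on $N$-vertex graphs. We prove this prediction unconditionally for the Sherali–Adams hierarchy on top of the basic SDP. For every $\epsilon>0$ we construct graphs in which all small sets have expansion at least $1-\epsilon$, while $N^{\Omega(1)}$ levels of the hierarchy report a small set of expansion at most $\epsilon$. Earlier gap instances of this kind survive only $N^{o(1)}$ levels.

The same construction gives an integrality gap of $\mu^{r-1-o(1)}$ at $N^{\Omega(1)}$ levels for Densest-$k$-SubHypergraph with arity $r$ and bias $\mu$. This yields the optimal exponent for every bias dependent CSP.

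## 1 Introduction

A biased CSP asks for a Boolean labeling of relative weight at most $\mu$ that satisfies as many constraints as possible. Ghoshal and Lee [GL22] showed that these problems are governed by Densest-$k$-SubHypergraph (D$k$SH). They also showed that the best approximation factor for D$k$SH of constant arity $r$ is $\Theta(\mu^{r-1}\log(1/\mu))$. Their hardness result, like many others for problems with global constraints, assumes SSEH [RS10, RST12].

For a regular graph $G$, let $\phi_G(S)$ be the probability that a random edge out of a random vertex of $S$ leaves $S$. SSEH states that for every $\epsilon>0$ there is a $\delta>0$ for which it is NP-hard to distinguish the following two cases: some set of measure $\delta$ has $\phi_G(S)\le\epsilon$, or all such sets have $\phi_G(S)\ge1-\epsilon$. It implies the Unique Games Conjecture. A proof of the latter was recently announced [Ope26], but no implication in the other direction is known.

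One way to test SSEH is through convex hierarchies. Level $R$ of a hierarchy can be solved in time $N^{O(R)}$, so SSEH and the Exponential Time Hypothesis together predict that $N^{o(1)}$ levels do not suffice. However, the gap instances built from the long code and the short code survive only $\exp((\log\log N)^{\Omega(1)})$ levels of Sherali–Adams with the basic SDP [BGH+12, KM13]. This leads to the following questions.

▷ *Does Small-Set Expansion require polynomially many levels of an SDP hierarchy?*

▷ *Can polynomially many levels improve the dependence on the bias for some biased CSP?*

### 1.1 Our Main Results

We answer both questions for the hierarchy studied in [RS09, KS09, BGH+12, KM13].

**Definition 1.1 (SA+SDP).** Let $|V|=N$. A *level-$R$ solution* consists of a distribution $\mathcal D_T$ on $\{0,1\}^T$ for every $T\subseteq V$ with $|T|\le R$, such that

1. the distributions agree on their common variables, and
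2. the $N\times N$ matrix $(\mathrm{Cov}(x_u,x_v))_{u,v}$ is positive semidefinite (psd).

The solution has *bias $\delta$* if, in addition,

3. $\mathbb E[x_u]=\delta$ and $\sum_v\mathbb E[x_ux_v]=\delta^2N$ for every $u$, and
4. $\delta N/2\le\sum_v\mathbb E[x_v\mid x_T=\alpha]\le2\delta N$ for every $|T|<R$ and every $\alpha$ in the support of $\mathcal D_T$.

Condition 2 is equivalent to the existence of the usual SDP vectors. Condition 4 is the full Sherali–Adams lift of the constraint $\delta N/2\le|S|\le2\delta N$. Graphs and hypergraphs may have parallel edges, and graphs may have loops.

**Theorem 1.2.** *For every $\epsilon\in(0,1)$ there is $\delta_0>0$ such that for every $\delta\in(0,\delta_0]$ there are $c>0$ and regular graphs $G$ on arbitrarily many vertices $N$ with the following properties.*

- **Completeness.** *There is a level-$N^c$ solution of bias $\delta$ with $\mathbb E_{(u,v)\sim G}\Pr[x_u=1,x_v=0]\le\epsilon\delta$.*
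- **Soundness.** *Every nonempty set $S$ of measure at most $\delta_0$ has $\phi_G(S)\ge1-\epsilon$.*

Since $\delta$ may be arbitrarily smaller than $\delta_0$, the theorem covers the version of SSEH with a range of volumes used in [RST12, GL22]. Our next result concerns D$k$SH.

**Theorem 1.3.** *For every $r\ge2$ and $\eta\in(0,1)$ there is $\mu_0>0$ such that for every $\mu\in(0,\mu_0]$ there are $c>0$ and $r$-uniform hypergraphs on arbitrarily many vertices $N$ with the following properties.*

- **Completeness.** *Some level-$N^c$ solution of bias $\mu/2$ induces at least a $\mu^{1+\eta}$ fraction of the hyperedges in expectation.*
- **Soundness.** *Every set of measure at most $\mu$ induces at most a $\mu^{r-\eta}$ fraction of the hyperedges.*

By Condition 4, this solution satisfies the lifted constraint $|S|\le\mu N$. For a predicate $\psi$, let $i(\psi)$ be the largest Hamming weight of an accepting string that is minimal under inclusion. The bias dependent predicates of [GL22] are those with $i(\psi)\ge2$.

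**Corollary 1.4.** *Let $i=i(\psi)\ge2$ and $\eta>0$. For all sufficiently small $\mu$, there are vertex weighted $\mu$-biased instances of $\psi$ whose optimum is at most $\mu^{i-\eta}$, while their value at $N^{\Omega(1)}$ levels of SA+SDP is at least $\mu^{1+\eta}$.*

The exponent $i-1$ of this gap is the one achieved by the algorithm of [GL22].

**A fourth moment inequality.** Our soundness analysis uses the following tool. We identify vectors in $\mathbb F_2^m$ with subsets of $[m]$.

**Theorem 1.5.** *For every $\zeta\in(0,1)$ there are constants $C_\zeta,B_\zeta\ge1$ for which the following holds. Let $\mathcal A$ be a family of subsets of $[m]$ of size at most $d$, where $d\ge1$. Suppose that for every $J\subseteq[m]$ with $|J|\le C_\zeta d$, at most $L$ members $z\in\mathcal A$ satisfy $|z\setminus J|\le\zeta d$. Then every $f:\mathbb F_2^m\to\mathbb R$ with Fourier support in $\mathcal A$ satisfies*
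$$\|f\|_4^4\le B_\zeta L\,\|f\|_2^4 .$$

The usual hypercontractive inequality has $9^d$ in place of $B_\zeta L$. We will have $d=\Theta(m)$ and $L=O(1)$.

**Remark 1.6.** We do not prove or refute SSEH. Definition 1.1 does not require the covariance matrix to remain psd after conditioning, and we claim no lower bound for the Lasserre hierarchy. The exponent $c$ is very small and we have not optimized it. Theorem 1.3 recovers the exponent of $\mu$ in [GL22], but not the logarithmic factor.

### 1.2 Related Works

**Algorithms.** Arora, Barak and Steurer [ABS10] gave a subexponential algorithm for Small-Set Expansion, based on enumerating the top eigenspace. Barak, Raghavendra and Steurer [BRS11] recovered such algorithms from SDP hierarchies by conditioning. Raghavendra and Tan [RT12] applied conditioning to CSPs with cardinality constraints.

**Integrality gaps.** For Sherali–Adams without the SDP, Charikar, Makarychev and Makarychev [CMM09] obtained gaps at polynomially many levels. With the SDP, the first gaps for Unique Games and cut problems held for $(\log\log N)^{\Omega(1)}$ levels [RS09, KS09]. The short code improved this to $\exp((\log\log N)^{\Omega(1)})$ levels for Unique Games [BGH+12]. Kane and Meka [KM13] reached $\exp(\Omega(\sqrt{\log\log N}))$ levels for uniform Sparsest Cut. Constant levels of Lasserre solve the Unique Games instances of [BGH+12] and their predecessors [BBH+12]. Lasserre gaps for Densest-$k$-Subgraph are known [BCG+12], with ratios far from $(k/N)^{1-o(1)}$.

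**Techniques.** Quotients of the hypercube by codes were studied by Khot and Naor [KN06], and in connection with local testability in [BGH+12, GVZ14]. Our codes are random, and we use no local testability. We take the idea of rounding a locally psd kernel from [CMM09], and that of repairing small errors by mixing from [RS09].

Theorem 1.5 is in the spirit of Bourgain's theorem on random $\Lambda(p)$ sets [Bou89], but its hypothesis is deterministic. Its proof uses the duality between multilinear and entropy inequalities [CC09], conditionally independent copies of an extremizer as in [GGMT25], and a fingerprinting procedure in the style of [KW82].

## 2 Overview

**The instance.** Let $\mathcal C\subseteq\mathbb F_2^m$ be a random linear code of codimension $\rho m$. Our vertex set is $\mathbb F_2^m/\mathcal C^\perp$, and an edge flips a constant number of random coordinates. The eigenfunctions are the characters $\chi_z$ with $z\in\mathcal C$. Those with large eigenvalue are the codewords of low weight.

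**The fractional solution.** In the hypercube, fixing a random set $J$ of $\lambda m$ coordinates gives a tiny set with low expansion. The quotient looks like the hypercube up to distance $m/10$. Hence any $2^{cm}$ vertices can imitate this solution. The resulting covariances decay like $(1-\lambda)^{\mathrm{dist}}$. The Fourier transform of this kernel has entropy of order $\lambda\log(1/\lambda)\,m$. If this is sufficiently larger than $\rho m$, then restricting it to $\mathcal C$ gives a psd matrix with almost the same entries.

**Why no true solution exists.** A subcube with fixed coordinates $J$ descends to the quotient only if there are codewords supported on $J$. A random code has few of them when $|J|\ll\rho m$. Both requirements can be met, by taking
$$\lambda\ll\rho\ll\lambda\log(1/\lambda).$$
Theorem 1.5 then rules out all small non-expanding sets, and not only subcubes.

## 3 Preliminaries

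Logarithms are in base $2$, and $h$ is the binary entropy function. For $z\in\mathbb F_2^m$ let $\chi_z(y)=(-1)^{z\cdot y}$. Norms of functions on the cube or its quotient are taken under the uniform probability measure. We use the following standard facts about entropy.

- **(E1)** A nonnegative integer random variable $\tau$ has $H(\tau)\le\mathbb E\tau+1$.
- **(E2)** $I(A;B)\le I(A';B')+H(A\mid A')+H(B\mid B')$.
- **(E3)** $I(X;Y\mid W)\le I(X;Y)+I(X,Y;W)$.

We also use the Hermite expansion of a threshold function [OD14].

**Fact 3.1.** *Let $g,g'$ be standard Gaussians with correlation $\varrho$, and let $\Pr[g\ge t_\delta]=\delta$. Then*
$$\mathrm{Cov}(\mathbf 1[g\ge t_\delta],\mathbf 1[g'\ge t_\delta])=\sum_{j\ge1}a_j\varrho^j ,$$
*where the $a_j\ge0$ depend only on $\delta$ and sum to $\delta(1-\delta)$. In particular, $\Pr[g\ge t_\delta>g']\to0$ as $\varrho\to1$.*

# Part I. Soundness

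## 4 Proof of Theorem 1.5

We first express the fourth moment through entropies. We then compare two independent ways of splitting a sum $X+Y$. The coordinates on which the two splittings disagree fall into small, nearly independent cells. The hypothesis lets us recover one cell for free, and this saving pays for all the error terms.

### 4.1 An Entropic Formulation

Assume that $\mathcal A$ is nonempty. For a random pair $(X,Y)\in\mathcal A^2$ define
$$\Delta(X,Y)=H(X,Y)-\tfrac12\big(H(X)+H(Y)+H(X+Y)\big).$$
Let $\Delta^*$ be the maximum over all distributions on $\mathcal A^2$.

**Lemma 4.1.** *If $f$ has Fourier support in $\mathcal A$, then $\|f\|_4^4\le2^{2\Delta^*}\|f\|_2^4$.*

*Proof.* Assume $\|f\|_2=1$. Let $a=|\hat f|$, let $Z$ be the $\ell_2$ norm of the convolution $a*a$, and let $b=(a*a)/Z$. By Parseval, $\|f\|_4^2\le Z$. Draw $(X,Y)=(x,y)$ with probability $a(x)a(y)b(x+y)/Z$. Since $a^2$ and $b^2$ are probability distributions, Gibbs' inequality gives
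$$H(X,Y)=\log Z+\tfrac12\,\mathbb E\log\frac1{a(X)^2a(Y)^2b(X+Y)^2}\ge\log Z+\tfrac12\big(H(X)+H(Y)+H(X+Y)\big).$$
Hence $\log Z\le\Delta^*$. ∎

For a random variable $W$, let $\Delta(X,Y\mid W)$ be the average of $\Delta$ over the conditional distributions. It is at most $\Delta^*$, and
$$\Delta(X,Y)=\Delta(X,Y\mid W)+I(X,Y;W)-\tfrac12\big(I(X;W)+I(Y;W)+I(X+Y;W)\big).$$
We record two consequences:
$$\Delta(X,Y)\le\Delta(X,Y\mid W)+I(X,Y;W),\tag{1}$$
$$\tfrac12\big(I(X;W)+I(Y;W)+I(X+Y;W)\big)\le H(W)+\Delta^*-\Delta(X,Y).\tag{2}$$

### 4.2 Two Splittings that Differ Only on Small Cells

Set $s=2^{\lceil4/\zeta\rceil}+1$ and $q=2^s$. Let $(X,Y)$ attain $\Delta^*$, and put $S=X+Y$. Let $(X_1,Y_1),\dots,(X_s,Y_s)$ be conditionally independent copies of $(X,Y)$ given $S$. Partition $S$ into the *cells*
$$U_\sigma=\{a\in S:\ \mathbf 1[a\in X_i]=\sigma_i\text{ for all }i\},\qquad\sigma\in\{0,1\}^s.$$

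Call a cell *big* if it has more than $\zeta d/2$ elements. Since $|S|\le2d$, there are at most $4/\zeta$ big cells. By the pigeonhole principle, two of the sets $X_i$ contain exactly the same big cells. Let $\mathcal E$ be the event that $X_1$ and $X_2$ do so. By symmetry, $\Pr[\mathcal E]\ge1/s^2$.

Define
$$\Gamma=H(X_1,Y_1,X_2,Y_2)-\tfrac12\big(H(X_1)+H(Y_1)+H(X_2)+H(Y_2)\big).$$
For every distribution on $\mathcal A^4$ with $X_1+Y_1=X_2+Y_2$, submodularity gives $\Gamma\le\Delta(X_1,Y_1)+\Delta(X_2,Y_2)\le2\Delta^*$. Our distribution attains equality.

Revealing whether $\mathcal E$ occurs lowers the average of $\Gamma$, and of each $\Delta(X_i,Y_i)$, by at most one bit. On the complement of $\mathcal E$ these quantities are still at most $2\Delta^*$ and $\Delta^*$. Therefore, conditioned on $\mathcal E$,
$$\Gamma\ge2\Delta^*-s^2\qquad\text{and}\qquad\Delta(X_i,Y_i)\ge\Delta^*-s^2\quad\text{for all }i.\tag{3}$$

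**For the rest of this section, all probabilities and entropies are conditioned on $\mathcal E$.** The distribution is still invariant under exchanging the indices $1$ and $2$, and $Y_2=X_1+Y_1+X_2$. Hence
$$\Gamma=H(X_1\mid Y_1,X_2)-I(Y_1;X_2)=H(X_1\mid Y_1,X_2)-I(X_1;Y_2).\tag{4}$$

Let $\Omega=\{\sigma:\sigma_1=1,\ \sigma_2=0\}$. The definitions give
$$X_1\subseteq Y_1\cup X_2\cup\bigcup_{\sigma\in\Omega}U_\sigma,\tag{5}$$
and for each $\sigma\in\Omega$ we have $U_\sigma\subseteq X_1\cap Y_2$ and $|U_\sigma|\le\zeta d/2$.

### 4.3 Sampling the Cells

Let $C_0\ge2$ be a constant to be fixed at the end. Let $\mathbf T=(T_1,T_2,\dots)$ be independent subsets of $[m]$, independent of all the $X_i,Y_i$. Each contains every coordinate independently with probability $1/d$. For $\sigma\in\Omega$ and $t\ge0$ define
$$
\begin{aligned}
A_{\sigma,t}&=(U_\sigma\cap T_1,\dots,U_\sigma\cap T_t),\\
J_{\sigma,t}&=\{a:\ \Pr[a\in U_\sigma\mid T_1,\dots,T_t,A_{\sigma,t}]\ge1/C_0\},\\
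\tau_\sigma&=\min\{t:\ |U_\sigma\setminus J_{\sigma,t}|\le\zeta d/(2q)\}.
\end{aligned}
$$
Put $A_\sigma=A_{\sigma,\tau_\sigma}$. Since $|U_\sigma|\le d$, we have $|J_{\sigma,t}|\le C_0d$. The procedure has stopped by the time every coordinate is sampled, so $\mathbb E\tau_\sigma<\infty$.

**Claim 4.2.** $H(A_\sigma\mid\mathbf T)\ge\dfrac{\zeta\log C_0}{4q}\,\mathbb E\tau_\sigma$.

*Proof.* Given $\mathbf T$, the probability of the observed value of $A_\sigma$ is at most the product, over $t\le\tau_\sigma$, of the probability of the observed $U_\sigma\cap T_t$ given $\mathbf T$ and $A_{\sigma,t-1}$. The sets $T_t,T_{t+1},\dots$ are independent of $U_\sigma$ and the past. Hence the $t$-th factor is at most $1/C_0$ whenever $T_t$ meets $U_\sigma\setminus J_{\sigma,t-1}$.

The event $\tau_\sigma\ge t$ is determined by $U_\sigma$ and $T_1,\dots,T_{t-1}$. On this event, $T_t$ meets $U_\sigma\setminus J_{\sigma,t-1}$ with probability at least $1-e^{-\zeta/(2q)}\ge\zeta/(4q)$. Taking logarithms and summing over $t$ proves the claim. ∎

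Let $\boldsymbol\tau=(\tau_\sigma)_{\sigma\in\Omega}$, let $\tau=\max_\sigma\tau_\sigma$, and let $n=\mathbb E\tau+1$. In this section, **$O(\cdot)$ hides constants that depend only on $s$, and in particular not on $C_0$.**

We write $H_*,I_*,\Delta_*$ for quantities conditioned on $(\mathbf T,\boldsymbol\tau)$. Since $\mathbf T$ is independent of the sets, (E1) gives
$$I\big((X_i,Y_i)_{i\le s};\mathbf T,\boldsymbol\tau\big)\le H(\boldsymbol\tau)=O(n).\tag{6}$$

For a set $Z$ determined by $(X_i,Y_i)_{i\le s}$, write $Z^*=(Z\cap T_1,\dots,Z\cap T_\tau)$. Suppose that always $|Z|\le2d$. The time $\tau$ is a stopping time when the sets $X_i,Y_i$ are known from the start. So by Wald's identity, $Z^*$ has at most $2\,\mathbb E\tau$ elements in expectation, counted with repetition.

The *mark* of a coordinate is the string of $s+1$ bits that records its membership in $S,X_1,\dots,X_s$. It also determines membership in each $Y_i$. We conclude that
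$$H_*(\text{marks of the elements of }Z^*\mid Z^*)=O(n).\tag{7}$$

### 4.4 The Sampled Cells are Nearly Independent

**Claim 4.3.** $H_*\big((A_\sigma)_{\sigma\in\Omega}\big)\ge\sum_{\sigma\in\Omega}H_*(A_\sigma)-O(n)$.

*Proof.* Fix $i$. Put $P=X_i\setminus Y_i$, $Q=Y_i\setminus X_i$, $D=X_i\cap Y_i$, and $W=(P^*,Q^*,D^*)$. By (1), (3) and (6), we have $\Delta_*(X_i,Y_i)\ge\Delta^*-O(n)$. Apply (2) for each value of $(\mathbf T,\boldsymbol\tau)$ and average. This gives
$$I_*(X_i;W)+I_*(Y_i;W)+I_*(S;W)\le2H_*(W)+O(n).$$

Given $(\mathbf T,\boldsymbol\tau)$, the sample $X_i^*$ is a function of $X_i$ and also a function of $W$. So by (7),
$$I_*(X_i;W)\ge H_*(X_i^*)\ge H_*(P^*,D^*)-O(n).$$
The same reasoning applies to $Y_i=Q\cup D$ and $S=P\cup Q$. Therefore
$$H_*(P^*,D^*)+H_*(Q^*,D^*)+H_*(P^*,Q^*)-2H_*(P^*,Q^*,D^*)=O(n).$$
The left side equals $I_*(P^*;Q^*,D^*)+I_*(Q^*;D^*\mid P^*)$. Hence $I_*(P^*;Q^*)=O(n)$.

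For $\Theta\subseteq\{0,1\}^s$ define
$$\Phi(\Theta)=I_*\big((U_\sigma^*)_{\sigma\in\Theta};(U^*_\sigma)_{\sigma\notin\Theta}\big).$$
The cells with $\sigma_i=1$ partition $P$, and the other cells partition $Q$. By (E2) and (7), $\Phi(\{\sigma:\sigma_i=b\})=O(n)$ for all $i$ and $b$.

The function $\Phi$ is nonnegative and submodular, so $\Phi(\Theta\cap\Theta')\le\Phi(\Theta)+\Phi(\Theta')$. Each singleton is an intersection of $s$ half-cubes, and thus $\Phi(\{\sigma\})=O(n)$.

Finally, $A_\sigma$ is a function of $U_\sigma^*$ given $\boldsymbol\tau$. By the chain rule, the entropy deficit in the claim is at most $\sum_{\sigma\in\Omega}\Phi(\{\sigma\})=O(n)$. ∎

### 4.5 Putting Things Together

**Lower bounding the mutual information.** Each cell indexed by $\Omega$ lies in $X_1\cap Y_2$. So the tuple $(A_\sigma)_{\sigma\in\Omega}$ is determined by $X_1^*$ with its marks, and also by $Y_2^*$ with its marks. By (E2) and (7),
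$$H_*\big((A_\sigma)_{\sigma\in\Omega}\big)\le I_*(X_1;Y_2)+O(n).$$
Combining this with (E3), (6) and Claim 4.3,
$$I(X_1;Y_2)\ge\sum_{\sigma\in\Omega}H_*(A_\sigma)-O(n).\tag{8}$$

**Upper bounding the conditional entropy.** Choose $\sigma^0\in\Omega$ maximizing $\mathbb E\tau_\sigma$, so that $\mathbb E\tau_{\sigma^0}\ge\mathbb E\tau/q$. From $\mathbf T$, $Y_1$, $X_2$ and the $A_\sigma$ with $\sigma\ne\sigma^0$, we can compute
$$J=Y_1\cup X_2\cup\bigcup_{\sigma\in\Omega\setminus\{\sigma^0\}}J_{\sigma,\tau_\sigma}.$$
This set has size at most $C_\zeta d$, where $C_\zeta:=2+qC_0$. By (5) and the stopping rule,
$$|X_1\setminus J|\le|U_{\sigma^0}|+q\cdot\frac{\zeta d}{2q}\le\zeta d .$$
The hypothesis of the theorem leaves at most $L$ possibilities for $X_1$. Using (6),
$$H(X_1\mid Y_1,X_2)\le\sum_{\sigma\in\Omega\setminus\{\sigma^0\}}H_*(A_\sigma)+\log L+O(n).\tag{9}$$

**Conclusion.** We have $H_*(A_{\sigma^0})\ge H(A_{\sigma^0}\mid\mathbf T)-H(\boldsymbol\tau)$. Thus (4), (8), (9) and Claim 4.2 give
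$$\Gamma\le\log L+c_s(\mathbb E\tau+1)-\frac{\zeta\log C_0}{4q^2}\,\mathbb E\tau ,$$
where $c_s$ depends only on $s$. Choose $C_0$ with $\zeta\log C_0\ge4q^2c_s$. Then $\Gamma\le\log L+c_s$, and (3) gives $2\Delta^*\le\log L+c_s+s^2$. Lemma 4.1 proves the theorem with $B_\zeta=2^{c_s+s^2}$. ∎

## 5 The Gap Instance

### 5.1 The Code

**Parameters of the Construction.** The inputs are an integer $K\ge1$ and a power of two $p\ge4$. We set the other parameters as follows.

- $\zeta=1/(200Kp)$.
- $\lambda\in(0,1/2)$ is a sufficiently small rational number.
- $\rho$ is a rational number with $h(\lambda/4)/8\le\rho\le h(\lambda/4)/6$.
- $t=\lceil4/\rho\rceil$, $L=2^t$ and $\Lambda=B_\zeta L$.
- $m$ is large, and $\rho m$, $\lambda m/4$ and $m/20$ are integers.
- $d=K\lambda m$ and $\ell=m/10$.

As $\lambda\to0$, we have $h(\lambda/4)/\lambda\to\infty$ and $h(\lambda/200)/h(\lambda/4)\to1/50$. We may therefore assume that
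$$\rho\le1/10,\qquad C_\zeta\,pK\lambda\le\rho/4,\qquad h(\lambda/200)\le\rho/4.\tag{10}$$

Let $\mathcal N=\{y\in\mathbb F_2^m:\binom m{|y|}\le2^{(1-2\rho)m}\}$. Then $|\mathcal N|\le(m+1)2^{(1-2\rho)m}$. Also, $\mathcal N$ contains all vectors of weight at most $\ell$, because $h(1/10)<0.47$.

**Lemma 5.1.** *Let $\mathcal C$ be the kernel of a uniformly random $\rho m\times m$ matrix $\mathsf H$ over $\mathbb F_2$. With probability $1-o(1)$ the following hold.*

- *(a) $\mathcal C^\perp$ has dimension $\rho m$ and minimum distance greater than $2\ell$.*
- *(b) For every $J$ with $|J|\le\rho m/4$, at most $L$ codewords $z\in\mathcal C$ satisfy $|z\setminus J|\le\lambda m/200$.*
- *(c) Every coset of $\mathcal C^\perp$ contains at most $L$ elements of $\mathcal N$.*

*Proof.* (a) Every nonzero combination of the rows is uniformly distributed. The failure probability is at most $2^{(\rho+h(1/5)-1)m}=o(1)$.

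For (b) and (c) we use the rank argument of Zyablov and Pinsker [ZP81]. A set of more than $L$ vectors contains $t$ linearly independent ones.

(b) By (10), for each $J$ there are at most $2^{\rho m/2}$ candidates $z$. Any $t$ independent candidates all lie in $\mathcal C$ with probability $2^{-t\rho m}$. The failure probability is at most $2^m2^{-t\rho m/2}\le2^{-m}$.

(c) For independent $w_1,\dots,w_t\in\mathbb F_2^{\rho m}$, the vectors $w_i\mathsf H$ are independent and uniform. Take a union bound over these and over a representative of the coset. The failure probability is at most $2^m(2^{\rho m}|\mathcal N|2^{-m})^t=o(1)$. ∎

Fix such a code. Our vertex set is
$$V=\mathbb F_2^m/\mathcal C^\perp,\qquad N=|V|=2^{(1-\rho)m}.$$
The functions $\chi_z$ with $z\in\mathcal C$ form an orthonormal basis for the functions on $V$.

> **Edge Distribution $G_k$**
>
> 1. Sample $u\in V$ uniformly.
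> 2. Sample $i_0,\dots,i_k\in[m]$ and $b_1,\dots,b_k\in\{0,1\}$ uniformly and independently.
> 3. Set $y=e_{i_0}+\sum_{j=1}^kb_je_{i_j}$, and output the edge $(u,u+y)$.

This defines a regular graph. Its transition operator $P_k$ has eigenvalue $(1-2|z|/m)(1-|z|/m)^k$ on $\chi_z$. For $|z|>d$, this eigenvalue is at most $e^{-kK\lambda}$ in absolute value.

### 5.2 Soundness Analysis

Let $\Pi$ be the projection onto the span of $\{\chi_z:z\in\mathcal C,\ |z|\le d\}$.

**Lemma 5.2.** *If $f=\Pi f$, then $\|f\|_p\le\Lambda^{1/2}\|f\|_2$. Consequently, every set $S\subseteq V$ of measure at most $\mu$ satisfies $\|\Pi\mathbf 1_S\|_2\le\Lambda^{1/2}\mu^{1-1/p}$.*

*Proof.* Let $\mathcal A$ be the set of codewords of weight at most $pd$. We have $C_\zeta pd\le\rho m/4$ and $\zeta pd=\lambda m/200$. By Lemma 5.1(b), Theorem 1.5 applies to $\mathcal A$, with $pd$ in place of $d$.

For $j=2,4,\dots,p/2$, the function $f^{j/2}$ has Fourier support in $\mathcal A$. Hence
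$$\|f\|_{2j}^{2j}=\|f^{j/2}\|_4^4\le\Lambda\|f^{j/2}\|_2^4=\Lambda\|f\|_j^{2j}.$$
Multiplying the factors $\Lambda^{1/(2j)}$ proves the first statement.

For the second, let $f=\Pi\mathbf 1_S$. By Hölder's inequality,
$$\|f\|_2^2=\langle\mathbf 1_S,f\rangle\le\mu^{1-1/p}\Lambda^{1/2}\|f\|_2.\qquad∎$$

# Part II. Completeness

## 6 The SA+SDP Solution

This section proves the following lemma.

**Lemma 6.1.** *Fix $\delta\in(0,1/2]$, $\xi\in(0,1)$ and an integer $b\ge2$. There is $c>0$ such that, for all large $m$, there is a level-$N^c$ solution of bias $\delta$ on $V$ with the following property. Whenever $u\in V$, $r\le b$ and $|y_1\cup\dots\cup y_r|\le b$,*
$$\Pr[x_{u+y_1}=\dots=x_{u+y_r}=1]\ge(1-\xi)(1-\lambda)^b\,\delta .$$

Using Fact 3.1, fix $\gamma\in(0,\xi/2]$ so small that
$$\Pr[g\ge t_\delta>g']\le\frac{\xi\delta}{2b}\qquad\text{whenever }\varrho\ge(1-\gamma)^{b+1}.\tag{11}$$
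Let $R=\lfloor N^c\rfloor$, where $c>0$ is small enough for the three requirements that appear below.

Call $u,v\in V$ *near* if the coset $u+v$ contains a vector of weight at most $\ell$, and *far* otherwise. By Lemma 5.1(a) such a vector is unique, and we denote it by $Y(u,v)$. For $\theta\in(0,1)$ define
$$M_\theta(u,v)=\begin{cases}\theta^{|Y(u,v)|}&\text{if }u,v\text{ are near},\\0&\text{otherwise.}\end{cases}$$

### 6.1 Local Distributions

For $J\subseteq[m]$, let $\Sigma_J(u,v)=M_{1-\gamma}(u,v)$ if $u,v$ are near and $Y(u,v)\cap J=\emptyset$. Let $\Sigma_J(u,v)=0$ otherwise.

**Claim 6.2.** *For every $J$ and every $T$ with $|T|\le R$, the matrix $(1-\gamma)\Sigma_J+\gamma I$ is psd on $T$.*

*Proof.* Let $J'$ contain each coordinate independently with probability $\gamma$. Write $u\sim v$ if $u,v$ are near and $Y(u,v)$ avoids $J\cup J'$. The $0/1$ matrix of this relation on $T$ has expectation $\Sigma_J$.

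Except with probability $R^2(1-\gamma)^{\ell/2}$, all related pairs in $T$ have $|Y(u,v)|\le\ell/2$. In that case, suppose $u\sim v\sim w$. The vector $Y(u,v)+Y(v,w)$ has weight at most $\ell$, so it equals $Y(u,w)$, and it avoids $J\cup J'$. Thus $\sim$ is an equivalence relation and its matrix is psd. In the exceptional case, the eigenvalues of the matrix are at least $-R$.

Hence $\Sigma_J\succeq-R^3(1-\gamma)^{\ell/2}I$ on $T$. Our first requirement on $c$ is that $R^3(1-\gamma)^{\ell/2}\le\gamma$, which proves the claim. ∎

> **Local Distribution $\mathcal G_T$**
>
> 1. Sample $J\subseteq[m]$, including each coordinate independently with probability $\lambda$.
> 2. Sample a centered Gaussian vector $(g_u)_{u\in T}$ with covariance $(1-\gamma)\Sigma_J+\gamma I$.
> 3. Output $x_u=\mathbf 1[g_u\ge t_\delta]$ for $u\in T$.

These distributions are consistent, and each $x_u$ has mean $\delta$ for every fixed $J$. By Fact 3.1, the covariance of $x_u$ and $x_v$ for $u\ne v$ is the $(u,v)$ entry of
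$$F=\sum_{j\ge1}a_j(1-\gamma)^jM_{\theta_j},\qquad\text{where }\theta_j=(1-\lambda)(1-\gamma)^j.\tag{12}$$
Note that $\theta_j\le1-\lambda$ for every $j$. This is the purpose of the random set $J$.

### 6.2 A Nearby Positive Semidefinite Matrix

**Claim 6.3.** *There is $c_1>0$ such that the following holds for all large $m$ and all $\theta\in(0,1-\lambda]$. There is a psd matrix $\widetilde M_\theta$ with zero row sums and constant diagonal whose entries are within $2^{-c_1m}$ of those of $M_\theta$.*

*Proof.* Let $\nu$ be the product distribution on $\mathbb F_2^m$ with bias $(1-\theta)/2\in[\lambda/2,1/2]$. It satisfies $\sum_z\nu(z)\chi_z(y)=\theta^{|y|}$. Put
$$\nu'(z)=\nu(z)\,\mathbf 1[|z|>\lambda m/4],\qquad\varphi(y)=\sum_z\nu'(z)\chi_z(y),$$
and define
$$\widetilde M_\theta(u,v)=\sum_{y\in u+v}\varphi(y)=2^{\rho m}\sum_{z\in\mathcal C}\nu'(z)\chi_z(u)\chi_z(v).$$
The last expression shows that $\widetilde M_\theta$ is psd with constant diagonal. Its row sums vanish because $\nu'(0)=0$. To estimate its entries, we split the coset $u+v$ into two parts.

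**Vectors in $\mathcal N$.** By the Chernoff bound, $|\varphi(y)-\theta^{|y|}|\le e^{-\lambda m/16}$ for every $y$. By Lemma 5.1(c), the coset has at most $L$ vectors in $\mathcal N$. These include $Y(u,v)$ if the pair is near, and all the others have weight greater than $\ell$. Their total contribution is therefore within $L\big(e^{-\lambda m/16}+(1-\lambda)^\ell\big)$ of $M_\theta(u,v)$.

**Vectors outside $\mathcal N$.** Since $\nu(z)$ is nonincreasing in $|z|$,
$$\max_z\nu'(z)\le\binom m{\lambda m/4}^{-1}\le(m+1)2^{-6\rho m}.$$
The value $\varphi(y)$ depends only on $|y|$. By Parseval,
$$\binom m{|y|}\varphi(y)^2\le2^m\sum_z\nu'(z)^2\le(m+1)2^{(1-6\rho)m}.$$
For $y\notin\mathcal N$ this gives $|\varphi(y)|\le\sqrt{m+1}\;2^{-2\rho m}$. The coset has $2^{\rho m}$ elements, so these vectors contribute at most $\sqrt{m+1}\;2^{-\rho m}$.

Both errors are exponentially small in $m$, uniformly in $\theta$. ∎

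### 6.3 Proof of Lemma 6.1

**Repairing the covariances.** Let $\widetilde F$ be obtained from (12) by replacing each $M_{\theta_j}$ with $\widetilde M_{\theta_j}$. It is psd, has zero row sums, and is entrywise within $2^{-c_1m}$ of $F$. Its diagonal is constant and lies in $[0,\delta(1-\delta)]$ for large $m$, because $F(u,u)\le(1-\gamma)\delta(1-\delta)$.

Choose $a\in[0,1]$ so that
$$\Sigma^*=(1-\gamma)\widetilde F+a\Big(I-\frac1N\mathbf 1\mathbf 1^\top\Big)$$
has diagonal $\delta(1-\delta)$. The matrix $\Sigma^*$ is psd with zero row sums. For $u\ne v$ define
$$e_{uv}=\frac{\Sigma^*(u,v)-(1-\gamma)F(u,v)}\gamma,\qquad\text{so that}\qquad|e_{uv}|\le\frac{2^{-c_1m}+1/N}\gamma .$$

Let $\mathcal B_T$ have density
$$1+\sum_{\{u,v\}\subseteq T}e_{uv}\,\frac{(x_u-\delta)(x_v-\delta)}{\delta^2(1-\delta)^2}$$
with respect to independent bits of mean $\delta$, where the sum is over pairs of distinct vertices. Our second requirement on $c$ is that $R^2\max|e_{uv}|\le\delta^2(1-\delta)^2/10$. The density then lies in $[0.9,1.1]$.

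Averaging over one variable removes exactly the terms that contain it, so the $\mathcal B_T$ are consistent distributions. They have means $\delta$ and covariances $e_{uv}$. Our solution is
$$\mathcal D_T=(1-\gamma)\,\mathcal G_T+\gamma\,\mathcal B_T .$$
It is consistent, has means $\delta$, and has covariance matrix exactly $\Sigma^*$. This proves Conditions 1–3 of Definition 1.1.

**The lifted size constraint.** Fix $T$ with $|T|<R$ and an assignment $\alpha$ in the support of $\mathcal D_T$. Let $v$ be far from every vertex of $T$.

Under $\mathcal G$, given $J$, the bit $x_v$ is independent of $x_T$ and has mean $\delta$. Under $\mathcal B$, the bounds on the density put its conditional mean in $[0.8\delta,1.25\delta]$. Hence $\mathbb E[x_v\mid x_T=\alpha]\in[0.8\delta,1.25\delta]$ under the mixture as well.

At most $R\,2^{0.47m}$ vertices are near $T$. Our third requirement on $c$ is that this number be $o(N)$, which is possible since $N\ge2^{0.9m}$. Condition 4 follows for large $m$.

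**The value.** With probability at least $(1-\lambda)^b$, the set $J$ avoids $y_1\cup\dots\cup y_r$. On this event, the Gaussians at the points $u+y_i$ have pairwise correlations at least $(1-\gamma)^{b+1}$. By (11) and a union bound, they all exceed $t_\delta$ with probability at least $(1-\xi/2)\delta$. The distribution $\mathcal G$ has weight $1-\gamma\ge1-\xi/2$ in the mixture. The stated bound follows. ∎

## 7 Proofs of the Main Results

*Proof of Theorem 1.2.* Take $p=4$ and $K=\lceil4\ln(2/\epsilon)/\epsilon\rceil$, and also require $\lambda\le\epsilon/8$. Let $G=G_k$ with $k=\lceil\ln(2/\epsilon)/(K\lambda)\rceil$, and let $\delta_0=(\epsilon/(2\Lambda))^2$.

**Completeness.** We have
$$(k+1)\lambda\le\ln(2/\epsilon)/K+2\lambda\le\epsilon/2.$$
Apply Lemma 6.1 with $b=k+1$ and $\xi=\epsilon/2$. Every edge $(u,v)$ then satisfies $\Pr[x_u=x_v=1]\ge(1-\epsilon/2)^2\delta\ge(1-\epsilon)\delta$. Hence $\Pr[x_u=1,x_v=0]\le\epsilon\delta$.

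**Soundness.** Let $S$ have measure $\mu\le\delta_0$. By Lemma 5.2,
$$\langle\mathbf 1_S,P_k\mathbf 1_S\rangle\le\|\Pi\mathbf 1_S\|_2^2+e^{-kK\lambda}\mu\le\Lambda\mu^{3/2}+\epsilon\mu/2\le\epsilon\mu .$$
Thus $\phi_G(S)\ge1-\epsilon$. ∎

*Proof of Theorem 1.3.* Take a power of two $p\ge2r/\eta$, and take $K=\lceil4r^2/\eta\rceil$. The constants $\lambda$ and $\Lambda$ depend only on $r$ and $\eta$. Put $k=\lceil r\ln(1/\mu)/(K\lambda)\rceil$.

A random hyperedge is $(u+y_1,\dots,u+y_r)$, where $u$ is uniform and the $y_i$ are independent steps of $G_k$. It has a repeated vertex with probability at most $r^2/m$. Deleting these hyperedges changes all values by $o(1)$, so it suffices to prove both bounds with a factor $2$ to spare.

**Completeness.** Apply Lemma 6.1 with $\delta=\mu/2$, $\xi=1/2$ and $b=r(k+1)$. Since $\lambda b\le r^2\ln(1/\mu)/K+2r$, each hyperedge is induced with probability at least
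$$\frac\mu4\,e^{-2\lambda b}\ge\frac{e^{-4r}}4\,\mu^{1+\eta/2}.$$
This exceeds $2\mu^{1+\eta}$ for small $\mu$.

**Soundness.** A set $S$ of measure at most $\mu$ induces a fraction $\mathbb E[(P_k\mathbf 1_S)^r]$ of the hyperedges. Write $P_k\mathbf 1_S=f+f'$ with $f=\Pi P_k\mathbf 1_S$. Since $0\le P_k\mathbf 1_S\le1$, comparing $|f|$ with $|f'|$ at each point gives
$$(P_k\mathbf 1_S)^r\le2^r|f|^r+4f'^2 .$$

By Lemma 5.2, $\|f\|_r\le\|f\|_p\le\Lambda\mu^{1-1/p}$. Also $\|f'\|_2^2\le e^{-2kK\lambda}\mu\le\mu^{2r+1}$. The induced fraction is therefore at most
$$(2\Lambda)^r\mu^{r-\eta/2}+4\mu^{2r+1},$$
which is below $\mu^{r-\eta}/2$ for small $\mu$. ∎

*Proof of Corollary 1.4.* We use the padding reduction of [GL22]. We may assume $\eta<1$. Let $\psi$ have arity $r$, and let $\beta$ be a minimal accepting string of weight $i$. Take the hypergraph of Theorem 1.3 with arity $i$, slack $\eta/2$ and bias $\mu'=(r-i+1)\mu$.

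Give its vertices weight $1$, and add $r-i$ dummy vertices of weight $N$ each. Turn each hyperedge into a constraint by placing its vertices on the support of $\beta$ and the dummies in the other positions.

A labeling of relative weight at most $\mu$ has total weight at most $\mu'N<N$, so it labels every dummy $0$. By the minimality of $\beta$, a constraint is then satisfied exactly when its hyperedge is induced. The optimum is thus at most $(\mu')^{i-\eta/2}\le\mu^{i-\eta}$ for small $\mu$.

Fixing the dummies to $0$ extends the SA+SDP solution and preserves the lifted weight constraint. Its value is at least $(\mu')^{1+\eta/2}\ge\mu^{1+\eta}$. ∎
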